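\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{lemB}{Lemma B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\newcommand{\CG}{\mathbb C G}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Ball}{\mathcal B}
\newcommand{\supp}{\operatorname{supp}}

\title{Countable groups with irreducible Koopman representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that a countable group has a faithful nonsingular action on a nonatomic space with irreducible Koopman representation if and only if it is an ICC group. The action can be chosen free and of Krieger's type $III_1$. For an amenable ICC group, the Koopman representation of a generic probability preserving action is irreducible on the orthocomplement of the constants. In particular, such an action is prime and has trivial centralizer.
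\end{abstract}

\maketitle

\section{Introduction}

The question of when a Koopman representation is irreducible was raised by Vershik \cite{Ve}; see also the discussion in \cite{DuGr}. We study it at the level of groups. Let $T=(T_g)_{g\in G}$ be a nonsingular action of a countable group $G$ on a standard $\sigma$-finite measure space $(X,\mu)$. \emph{All actions in this paper are on nonatomic spaces.} The Koopman representation of $T$ is given by
$$
U_T(g)f:=f\circ T_g^{-1}\sqrt{\frac{d\mu\circ T_g^{-1}}{d\mu}},\qquad f\in L^2(X,\mu).
$$
If $\mu$ is an invariant probability, the constants are fixed. One then considers the restriction $U_T^0$ of $U_T$ to their orthocomplement $L^2_0(X,\mu)$.

\begin{problem}
Which countable groups have a nonsingular action $T$ with $U_T$ irreducible? Which have a probability preserving action $T$ with $U^0_T$ irreducible?
\end{problem}

The earlier results known to us treat particular classes of groups. In the nonsingular case these include boundary actions of free groups \cite{FiPi}, of lattices in semisimple Lie groups \cite{CoSt}, of fundamental groups of compact negatively curved manifolds \cite{BaMu} and of hyperbolic groups \cite{Ga}. They also include the Higman--Thompson groups \cite{Du} and weakly branch groups (\cite{DuGr}, \cite{DaDu}). In the probability preserving case the standard examples are the dense subgroups of the group of all measure preserving transformations, which acts irreducibly on $L^2_0$ (see \cite{Gl}). In all these cases the group comes with a distinguished action, and the proof uses its special features.

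We answer the first question for all countable groups. Recall that $G$ is \emph{ICC} if it is nontrivial and every conjugacy class other than $\{e\}$ is infinite.

\begin{theorem}\label{main1}
The following are equivalent for a countable group $G$.
\begin{enumerate}
\item[(i)] $G$ is ICC.
\item[(ii)] $G$ has a faithful nonsingular action whose Koopman representation is irreducible.
\item[(iii)] $G$ has a continuum of free nonsingular actions of type $III_1$ whose Koopman representations are irreducible and pairwise inequivalent.
\end{enumerate}
\end{theorem}

We answer the second question for all amenable groups. Let $\mathcal A_G$ be the Polish space of measure preserving $G$-actions on a fixed standard nonatomic probability space, with the weak topology.

\begin{theorem}\label{main2}
The following are equivalent for a countable amenable group $G$.
\begin{enumerate}
\item[(i)] $G$ is ICC.
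\item[(ii)] There is a faithful $T\in\mathcal A_G$ such that $U_T^0$ is irreducible.
\item[(iii)] The free actions $T$ with $U_T^0$ irreducible form a dense $G_\delta$ in $\mathcal A_G$.
\end{enumerate}
\end{theorem}

This applies, for instance, to the lamplighter group, to the Baumslag--Solitar group $BS(1,2)$ and to the group of finitary permutations of $\mathbb N$. We do not settle the second question for nonamenable groups.

If faithfulness is not required, the condition becomes that $G$ has an ICC quotient. A finitely generated group has no ICC quotient exactly when it is virtually nilpotent (\cite{DuMc}, \cite{Mc}). Hence we obtain the following.

\begin{corollary}
A finitely generated group has a nonsingular action with irreducible Koopman representation if and only if it is not virtually nilpotent.
\end{corollary}

A generic $\mathbb Z$-action has roots of all orders \cite{Ki} and is not simple \cite{Ag}. Amenable ICC groups behave in the opposite way.

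\begin{corollary}\label{msj}
A generic probability preserving action of a countable amenable ICC group is weakly mixing and prime, and its centralizer is trivial. Each of its $2$-fold self-joinings is a convex combination of the diagonal joining and the product joining.
\end{corollary}

The proof of Theorem~\ref{main1} has a parallel in the work of Danilenko and Lema\'nczyk \cite{DaLe} on cocycles of product type. They use mixing and an infinite product structure to show that an invariant set is also invariant under the ``finitary'' transformations, which change only finitely many coordinates. They then derive the ergodicity of the finitary group from asymptotic translation invariance. We work with commuting operators rather than invariant sets. Our main tool is Lemma~\ref{trans}, used with two ingredients that play the following roles:
\begin{itemize}
\item[---] asymptotic invariance under \emph{right} translations confines a vector of $\ell^2(G)$ to a part of the regular representation of small von Neumann dimension;
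\item[---] the ICC property, which is a mixing property of the conjugation action, allows the \emph{left} translates of such a vector to be almost independent.
\end{itemize}
Together they show that every finitary operator is a strong limit of operators from the group algebra.

Two ideas are borrowed. The choice of generic group elements in Lemma~\ref{xi} is a variant of the switching elements of \cite{FHTV}. The difference between left and right translations in groups with infinite conjugacy classes was exploited, for nonsingular Bernoulli shifts, in \cite{AvKo}.

Section~1 contains the necessity of the ICC condition (Proposition~\ref{nec}) and the transitivity lemma on which both constructions rest. In Section~2 we build the nonsingular actions and prove Theorem~\ref{main1} (see Theorem~\ref{nonsing}). Section~3 deals with probability preserving actions of amenable groups. Theorem~\ref{main2} (see Theorem~\ref{generic}) and Corollary~\ref{msj} are proved there.

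\section{Koopman representations and the group algebra}

\subsection{Notation}
We identify the group algebra $\CG$ with the finitely supported functions on $G$. The product is convolution, and $a^*(g)=\overline{a(g^{-1})}$. Unitary representations are extended to $\CG$ by linearity. Let
$$
\Ball:=\{a\in\CG\mid \|\pi(a)\|\le1\text{ for every unitary representation $\pi$ of $G$}\}.
$$
By the Kaplansky density theorem, $\pi(\Ball)$ is strongly dense in the unit ball of $\pi(G)''$ for every $\pi$.

Let $M\supset\CG$ be the von Neumann algebra of the left regular representation. We denote its norm by $\|\cdot\|$ and its canonical faithful trace by $\tau$. Put $\|x\|_2:=\tau(x^*x)^{1/2}$ and $\|x\|_{L^1}:=\tau(|x|)$. On $\CG$ the norm $\|\cdot\|_2$ is the norm of $\ell^2(G)$. The sum of the absolute values of the coefficients of $a\in\CG$ is denoted by $\|a\|_{\ell^1}$.

\subsection{Necessity of the ICC condition}
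The next proposition gives the implications (ii)$\Rightarrow$(i) in Theorems~\ref{main1} and~\ref{main2}. The implications (iii)$\Rightarrow$(ii) are trivial.

\begin{proposition}\label{nec}
Let $T$ be a faithful nonsingular $G$-action. Suppose that $U_T$ is irreducible, or that $T$ is probability preserving and $U_T^0$ is irreducible. Then $G$ is ICC.
\end{proposition}

\begin{proof}
We may assume that $\mu$ is a probability. The representation is infinite dimensional, so $G\neq\{e\}$. Suppose that $K\ne\{e\}$ is a finite conjugacy class, and fix $k_0\in K$. Since $T$ is faithful and $\mu$ is nonatomic, there is a set $A$ of positive measure such that $A\cap T_{k_0}A=\emptyset$ and $A':=A\cup\bigcup_{k\in K}T_kA$ is not conull.

The operator $\sum_{k\in K}U_T(k)$ commutes with $U_T(G)$. In both cases Schur's lemma gives constants $c,c'$ with
$$
\sum_{k\in K}U_T(k)1_A=c1_A+c'.
$$
The left side vanishes off $A'$, so $c'=0$. It is strictly positive on $T_{k_0}A$, so $c'>0$. This is a contradiction.
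\end{proof}

\subsection{A transitivity lemma}
We will use the Powers--St\o rmer inequality in the following form (see \cite{Ha}).

\begin{thmA}
If $x,y$ are positive elements of a von Neumann algebra with a finite faithful normal trace, then $\|x-y\|_2^2\le\|x^2-y^2\|_{L^1}$.
\end{thmA}

In the next lemma one should think of $b$ as the average of a large number $N$ of distinct group elements. Then $\|b\|_2=N^{-1/2}$, and $\eta b$ is close to $\eta$ whenever $\eta$ is almost invariant under right translation by these elements. The use of polar decompositions in the proof is the same as in Uhlmann's theorem \cite{Uh}.

\begin{lemma}\label{trans}
Let $\eta_1,\dots,\eta_n,\eta'_1,\dots,\eta'_n\in\CG$, let $b\in M$ with $\|b\|\le1$, and let $\theta>0$. Suppose that
$$
\|b\|_2\sum_{i,j=1}^n\|\eta_i^*\eta_j-{\eta_i'}^*\eta_j'\|_2<\theta^2.
$$
Then there is $a\in\Ball$ such that for every $i$,
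$$
\|a\eta_i-\eta_i'\|_2<\|\eta_i-\eta_ib\|_2+\|\eta_i'-\eta_i'b\|_2+\theta.
$$
\end{lemma}

\begin{proof}
Consider the $n\times n$ matrices over $M$ with the trace $\operatorname{Tr}\otimes\tau$. Let $x$ be the matrix with first row $(\eta_1b,\dots,\eta_nb)$ and zero entries elsewhere. Define $x'$ in the same way from the $\eta_i'$. Let $x=u|x|$ and $x'=u'|x'|$ be the polar decompositions.

Only the first rows of $u$ and $u'$ can be nonzero. Hence $u'u^*$ has at most one nonzero entry, in position $(1,1)$. We denote this entry by $a_0$. Then $\|a_0\|\le1$ and $u'u^*x-x'=u'(|x|-|x'|)$. By Theorem~A and the Cauchy--Schwarz inequality,
\begin{align*}
\sum_i\|a_0\eta_ib-\eta_i'b\|_2^2
&\le\|x^*x-{x'}^*x'\|_{L^1}
\le\sum_{i,j}\|b^*(\eta_i^*\eta_j-{\eta_i'}^*\eta_j')b\|_{L^1}\\
&\le\|b\|_2\sum_{i,j}\|\eta_i^*\eta_j-{\eta_i'}^*\eta_j'\|_2<\theta^2 .
\end{align*}
By the triangle inequality, $a_0$ satisfies the required strict inequalities. It remains to approximate $a_0$ strongly by an element of $\Ball$.
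\end{proof}

Thus the differences $\eta_i^*\eta_j-{\eta_i'}^*\eta_j'$ need not be small. It suffices to keep them bounded in $\ell^2(G)$ while $\|b\|_2\to0$.

\section{Nonsingular actions of ICC groups}

\subsection{Asymptotically invariant positive vectors}
A nonamenable group has no almost invariant vectors in $\ell^2(G)$. The following substitute exists in every infinite group.

\begin{lemma}\label{zeta}
Let $G$ be infinite and $\delta>0$. There are $\zeta,b\in\CG$ such that $\zeta$ has nonnegative coefficients and
$$
\|\zeta\|_2=1,\qquad\|b\|\le1,\qquad\|b\|_2<\delta,\qquad\|\zeta-\zeta b\|_2<\delta.
$$
\end{lemma}

\begin{proof}
Take a finite set $E\ni e$ with $|E|>\delta^{-2}$, and let $G_0$ be the subgroup it generates. Put $x:=1_E^*1_E/\|1_E\|^2$. This is a positive element of $M$ of norm $1$. Its coefficients are nonnegative, and its support $E^{-1}E$ generates $G_0$. Let $\sigma$ be the spectral distribution of $x$ with respect to $\tau$. Since $\tau$ is faithful, $1\in\supp\sigma\subset[0,1]$.

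We show that $\sigma(\{1\})<\delta^2$. Let $v\in\ell^2(G_0)$ be real with $xv=v$. Then $\langle x|v|,|v|\rangle\ge\langle xv,v\rangle=\|v\|_2^2$. Hence $|v|$ is fixed by $x$, and so are the positive and negative parts of $v$. A nonzero nonnegative fixed vector is strictly positive on $G_0$, because $\supp x$ is symmetric and generates $G_0$. Thus every nonzero real fixed vector has a strict constant sign. It follows that the fixed space of $x$ in $\ell^2(G_0)$ has dimension at most $1$.

This space is invariant under right translations by $G_0$. If it is nonzero, these translations fix its unique positive unit vector, which is therefore constant. So either $\sigma(\{1\})=0$, or $G_0$ is finite and $\sigma(\{1\})=|G_0|^{-1}<\delta^2$.

We have $\|x^k\|_2^2=\int t^{2k}d\sigma\to\sigma(\{1\})$. Fix $k$ such that $b:=x^k$ satisfies $\|b\|_2<\delta$. For $\zeta:=x^m/\|x^m\|_2$,
$$
\|\zeta-\zeta b\|_2^2=\frac{\int t^{2m}(1-t^k)^2\,d\sigma(t)}{\int t^{2m}\,d\sigma(t)} .
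$$
This tends to $0$ as $m\to\infty$, because $1\in\supp\sigma$.
\end{proof}

Call a subset of $G$ \emph{thin} if it is covered by finitely many cosets of subgroups of infinite index. The following is due to B.~H.~Neumann \cite{Ne}.

\begin{lemB}
A group is not a thin subset of itself.
\end{lemB}

Let $G$ be ICC. Then finite sets are thin. Moreover,
\begin{equation}\label{thin}
\{g\in G\mid ug=gv\}\text{ is thin whenever }(u,v)\ne(e,e).
\end{equation}
Indeed, if this set is nonempty then $u\ne e$ and the set is a coset of the centralizer of $u$.

\begin{lemma}\label{xi}
Let $G$ be ICC, let $F\ni e$ be a finite subset of $G$ and let $\delta>0$. There are $\xi,b\in\CG$ such that $\xi$ has nonnegative coefficients, $\|\xi\|_2=1$ and
\begin{enumerate}
\item[(i)] the multiplication map $F\times\supp\xi\to G$ is one-to-one;
\item[(ii)] $\|b\|\le1$, $\|b\|_2<\delta$ and $\|\xi-\xi b\|_2<\delta$;
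\item[(iii)] $\|\xi^*s\xi\|_2\le2$ for each $s\in S:=F^{-1}F\setminus\{e\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\zeta$ and $b$ from Lemma~\ref{zeta}. Put $A:=\supp\zeta\cup\supp(\zeta b)$ and fix an integer $m\ge4\|\zeta\|_{\ell^1}^2$. We choose $g_1,\dots,g_m\in G$ one after another so that:
\begin{enumerate}
\item[(a)] the sets $fg_jA$, where $f\in F$ and $1\le j\le m$, are pairwise disjoint;
\item[(b)] for each $s\in S$, the elements $p^{-1}g_i^{-1}sg_jp'$ are distinct for distinct quadruples $(i,j,p,p')$ with $i<j$ and $p,p'\in A$;
\item[(c)] for each $s\in S$, the sets $A^{-1}g_j^{-1}sg_jA$, where $1\le j\le m$, are pairwise disjoint.
\end{enumerate}
By Lemma~B it suffices to check that, once $g_1,\dots,g_{j-1}$ are chosen, only a thin set of values of $g_j$ is excluded. For (a) and (c) this follows directly from \eqref{thin}. In (b), a coincidence with an element whose second index is less than $j$ excludes finitely many values. A coincidence between $(i_1,j,p_1,p_1')$ and $(i_2,j,p_2,p_2')$ means that $ug_j=g_jv$, where
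$$
u=s^{-1}g_{i_2}p_2(g_{i_1}p_1)^{-1}s,\qquad v=p_2'(p_1')^{-1}.
$$
By (a), $(u,v)=(e,e)$ only if the two quadruples are equal. So \eqref{thin} applies again.

Put $\xi:=m^{-1/2}\sum_jg_j\zeta$. Condition (a) gives $\|\xi\|_2=1$, property (i) and the equality $\|\xi-\xi b\|_2=\|\zeta-\zeta b\|_2$. This proves (ii). For $s\in S$ we write
$$
m\,\xi^*s\xi=P_s+(P_{s^{-1}})^*+\sum_j\zeta^*g_j^{-1}sg_j\zeta,
\quad\text{where }P_s:=\sum_{i<j}\zeta^*g_i^{-1}sg_j\zeta.
$$
By (b), $\|P_s\|_2^2=\|P_{s^{-1}}\|_2^2=m(m-1)/2$. By (c), the terms of the sum over $j$ have disjoint supports. Each of them has norm at most $\|\zeta\|_{\ell^1}$. Therefore $\|\xi^*s\xi\|_2\le\sqrt2+\frac12<2$.
\end{proof}

A \emph{signed permutation} of a finite set $F\subset G$ is a unitary operator $u$ on $\ell^2(F)\subset\CG$ that maps each $f\in F$ to $\pm f'$ for some $f'\in F$.

\begin{corollary}\label{step}
Let $G$ be ICC, let $F\ni e$ be finite and let $\epsilon>0$. There is $\xi\in\CG$ with nonnegative coefficients and $\|\xi\|_2=1$ such that $F\times\supp\xi\to G$ is one-to-one and the following holds. For each signed permutation $u$ of $F$ there is $a\in\Ball$ with
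$$
\|av\xi-(uv)\xi\|_2\le\epsilon\|v\|_2\quad\text{for all }v\in\ell^2(F).
$$
\end{corollary}

\begin{proof}
Take $\xi$ and $b$ from Lemma~\ref{xi}. For $f\in F$ put $\eta_f:=f\xi$ and $\eta'_f:=(uf)\xi$. The element $\eta_f^*\eta_{f'}-{\eta'_f}^*\eta'_{f'}$ vanishes if $f=f'$. If $f\ne f'$, its $\ell^2$-norm is at most $4$. Lemma~\ref{trans} gives $a\in\Ball$ with $\|af\xi-(uf)\xi\|_2<2\delta+2|F|\sqrt\delta$ for all $f\in F$. It suffices to take $\delta$ so small that $|F|^{1/2}(2\delta+2|F|\sqrt\delta)\le\epsilon$.
\end{proof}

\subsection{Construction of the actions}
We use the $(C,F)$-construction, which goes back to del Junco \cite{dJ}. See \cite{DaVi} for its nonsingular version for arbitrary countable groups.

Let $G$ be ICC. Enumerate $G$ and fix a parameter $t\in(0,1)$. Put $F_0:=\{e\}$. For $n\ge1$ we define inductively a nonnegative unit vector $\xi_n\in\CG$, its support $C_n$ and a finite set $F_n\ni e$.
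\begin{itemize}
\item[---] If $n$ is odd, $\xi_n$ is given by Corollary~\ref{step} with $F=F_{n-1}$ and $\epsilon=1/n$. For each signed permutation $u$ of $F_{n-1}$ we denote the corresponding element of $\Ball$ by $a_{n,u}$.
\item[---] If $n$ is even, $C_n:=\{e,c_n\}$ for some $c_n\notin F_{n-1}^{-1}F_{n-1}$. The ratio $\xi_n(c_n)^2/\xi_n(e)^2$ is $t$, $\frac12$ or $\frac13$ according as $n\equiv0$, $2$ or $4\pmod 6$.
\item[---] $F_n:=\{e\}\cup L_nF_{n-1}C_n$. Here $L_n$ is a finite set that contains $e$, the first $n$ elements of $G$ and, for odd $n$, the supports of all $a_{n,u}$.
\end{itemize}
The sets $C_n$, $F_n$ and the elements $a_{n,u}$ are chosen independently of $t$.

Let $X_n:=F_n\times C_{n+1}\times C_{n+2}\times\cdots$. The map $(f,c,c',\dots)\mapsto(fc,c',\dots)$ embeds $X_{n-1}$ into $X_n$. Let $X$ be the increasing union of the $X_n$. For $f\in F_n$, the \emph{cylinder} $[f]_n$ is the set of points of $X_n$ with first coordinate $f$.

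Put $\kappa_n(c):=\xi_n(c)^2$. This is a probability on $C_n$. Define weights $w_n$ on $F_n$ by $w_0(e):=1$, by $w_n(fc):=w_{n-1}(f)\kappa_n(c)$ on $F_{n-1}C_n$, and by $w_n:=1$ on the rest of $F_n$. The measures $w_n\otimes\kappa_{n+1}\otimes\kappa_{n+2}\otimes\cdots$ on the $X_n$ are consistent. They define a $\sigma$-finite measure $\mu_t$ on $X$. It is nonatomic because of the even steps.

Let $g\in G$ and $x\in X$. For all large $n$ we have $x=(f,c,c',\dots)\in X_n$ with $gf\in F_n$. We set $T_gx:=(gf,c,c',\dots)$. This does not depend on $n$ and defines a free Borel action $T$ of $G$. If $f,gf\in F_n$, then $T_g$ maps $[f]_n$ onto $[gf]_n$ with constant Radon--Nikodym derivative $w_n(gf)/w_n(f)$. Hence $T$ is $\mu_t$-nonsingular. We denote its Koopman representation by $U_t$.

Define isometries $J_n:\ell^2(F_n)\to L^2(X,\mu_t)$ by $J_nf:=w_n(f)^{-1/2}1_{[f]_n}$. Their ranges increase and have dense union. It follows from the definitions that
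\begin{align}
J_{n-1}v&=J_n(v\xi_n)&&\text{for }v\in\ell^2(F_{n-1}),\label{J1}\\
U_t(a)J_nv&=J_n(av)&&\text{for $v\in\ell^2(F_n)$ with }\supp a\cdot\supp v\subset F_n.\label{J2}
\end{align}

\subsection{Irreducibility and Krieger's type}
A real number $\rho$ is an \emph{essential value} of the Radon--Nikodym cocycle if the following holds. For each set $A$ of positive measure and each $\epsilon>0$, there are $g\in G$ and a subset $A_0\subset A$ of positive measure such that $T_gA_0\subset A$ and $|\log\frac{d\mu\circ T_g}{d\mu}-\rho|<\epsilon$ on $A_0$. For an ergodic action the essential values form a closed subgroup of $\mathbb R$. The action is \emph{of type $III_1$} if this subgroup is $\mathbb R$.

The next theorem completes the proof of Theorem~\ref{main1}.

\begin{theorem}\label{nonsing}
The representations $U_t$, $0<t<1$, are irreducible and pairwise inequivalent. Each system $(X,\mu_t,T)$ is of type $III_1$.
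\end{theorem}

\begin{proof}
Let $u$ be a signed permutation of $F_k$, say $uf=\varepsilon(f)\gamma(f)$ with $\varepsilon(f)=\pm1$ and $\gamma$ a permutation of $F_k$. We associate with it a \emph{finitary} unitary operator $\widehat u$ on $L^2(X,\mu_t)$. First multiply by the function that equals $\varepsilon(f)$ on $[f]_k$ and $1$ off $X_k$. Then apply the Koopman operator of the transformation that acts by $\gamma$ on the first coordinate of $X_k$ and is the identity off $X_k$.

For $m\ge k$ let $u_m$ be the signed permutation of $F_m$ that maps $fc$ to $(uf)c$, for $f\in F_k$ and $c\in C_{k+1}\cdots C_m$, and fixes the other elements of $F_m$. It does not depend on $t$, and $\widehat uJ_m=J_mu_m$.

\smallskip
\textbf{Claim I.} \emph{$U_t(a_{n,u_{n-1}})\to\widehat u$ strongly as $n\to\infty$ along the odd integers.}
\smallskip

Let $n>k$ be odd, let $a:=a_{n,u_{n-1}}$ and let $v\in\ell^2(F_{n-1})$. By \eqref{J1}, \eqref{J2} and the choice of $F_n$,
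$$
U_t(a)J_{n-1}v=J_n(av\xi_n)\qquad\text{and}\qquad\widehat uJ_{n-1}v=J_n((u_{n-1}v)\xi_n).
$$
Thus $U_t(a)-\widehat u$ has norm at most $1/n$ on the range of $J_{n-1}$. These ranges increase to a dense subspace and $\|U_t(a)\|\le1$. This proves Claim~I.

Let a bounded operator $Q$ commute with $U_t(G)$. By Claim~I it commutes with all finitary operators. Taking $\gamma$ to be the identity, we see that $Q$ commutes with multiplication by the indicator of each cylinder. The cylinders generate the Borel $\sigma$-algebra, so $Q$ is multiplication by some $\psi\in L^\infty(X,\mu_t)$. Taking $\varepsilon\equiv1$, we see that for each $m$ the restriction of $\psi$ to $X_m$ does not depend on the first coordinate. Hence the restriction of $\psi$ to each $X_k$ is measurable with respect to the tail $\sigma$-algebra of this product space. By the Kolmogorov 0-1 law, $\psi$ is constant on each $X_k$, and hence on $X$. Thus $U_t$ is irreducible. In particular, $T$ is $\mu_t$-ergodic.

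Suppose that a unitary operator intertwines $U_t$ and $U_{t'}$. The elements $a_{n,u}$ do not depend on the parameter. So, by Claim~I, this operator intertwines the multiplications by the indicators of cylinders, and therefore by all bounded Borel functions. It follows that $\mu_t\sim\mu_{t'}$. For $t\ne t'$, however, the restrictions of these measures to $X_0$ are mutually singular by Kakutani's theorem \cite{Ka}. Hence $t=t'$.

\smallskip
\textbf{Claim II.} \emph{For $\lambda\in\{\frac12,\frac13\}$, the number $\log\lambda$ is an essential value.}
\smallskip

Let $\mu_t(A)>0$. By the martingale convergence theorem, for every large $n$ there is a cylinder $[f]_{n-1}$ in which $A$ has relative measure greater than $\frac78$. Choose such an even $n$ with $\kappa_n(c_n)=\lambda\kappa_n(e)$. Both values of $\kappa_n$ are at least $\frac14$. Hence $A$ has relative measure greater than $\frac12$ in both $[f]_n$ and $[fc_n]_n$. For $g:=fc_nf^{-1}$, the map $T_g$ takes the first of these cylinders onto the second with constant derivative $\lambda$. So $A_0:=[f]_n\cap A\cap T_g^{-1}A$ has positive measure, and Claim~II follows.

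Since $\log2$ and $\log3$ generate a dense subgroup of $\mathbb R$, the action is of type $III_1$.
\end{proof}

\begin{remark}
Suppose that the ICC group $G$ has an infinite amenable subgroup. In Lemma~\ref{zeta} we can then take $b$ to be an average of elements of this subgroup and $\zeta$ to be the normalized indicator of a right F\o lner set in it. Then $\xi$ in Lemma~\ref{xi} is constant on its support. Take $\kappa_n$ uniform for even $n$ as well, and take each $w_n$ constant on $F_n$. The proof of irreducibility is unchanged, and the resulting measure is invariant. It is infinite, since otherwise the constants would span an invariant subspace. Thus $G$ has a free infinite measure preserving action with irreducible Koopman representation.
\end{remark}

\section{Probability preserving actions of amenable ICC groups}

Throughout this section $G$ is a countable amenable ICC group.

\subsection{F\o lner sets and two-sided cells}
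Fix an increasing F\o lner sequence $(\Phi_n)_{n=1}^\infty$ of symmetric finite sets containing $e$. By symmetry, it is both left and right F\o lner. We need the Ornstein--Weiss quasitower theorem (\cite{OrWe}; see also \cite[Chapter~4]{KeLi}). It is important that $r$ below depends only on $\delta$.

\begin{thmC}
For each $\delta\in(0,\frac12)$ there is $r\in\mathbb N$ with the following property. Let $R$ be a free probability preserving $G$-action and let $n_0\in\mathbb N$. Then there are terms $\Psi_1,\dots,\Psi_r$ of the sequence $(\Phi_n)_{n\ge n_0}$, a finite set $I$, and for each $i\in I$ a measurable set $B_i$, an index $l(i)\le r$ and a set $\Theta_i\subset\Psi_{l(i)}$, such that:
\begin{itemize}
\item[---] $|\Theta_i|\ge(1-\delta)|\Psi_{l(i)}|$;
\item[---] the sets $R_gB_i$, where $i\in I$ and $g\in\Theta_i$, are pairwise disjoint, and their union has measure at least $1-\delta$.
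\end{itemize}
\end{thmC}

The ICC property is used through the following mixing statement.

\begin{lemma}\label{conj}
For each $s\ne e$,
$$
\lim_{n\to\infty}\ \max_{s'\in G}\frac{|\{g\in\Phi_n\mid g^{-1}sg=s'\}|}{|\Phi_n|}=0.
$$
The same holds with $gsg^{-1}$ in place of $g^{-1}sg$.
\end{lemma}

\begin{proof}
The set $Y$ of solutions of $g^{-1}sg=s'$ is empty or a right coset of the centralizer of $s$. Take $u_1,\dots,u_N$ from distinct left cosets of this centralizer. The sets $u_iY$ are pairwise disjoint, and $|\Phi_n\cap Y|\le|\Phi_n\cap u_iY|+|u_i\Phi_n\setminus\Phi_n|$. Summing over $i$ gives $N|\Phi_n\cap Y|\le(1+o(1))|\Phi_n|$, uniformly in $s'$. Since $N$ is arbitrary, the first assertion follows. The second follows from it because $\Phi_n$ is symmetric.
\end{proof}

\begin{lemma}\label{cells}
Let $D,E\subset G$ be finite sets containing $e$, and let $\delta>0$. There are finite sets $K,H\subset G$ with the following property. For every large $n$ there are maps $k:G\to K$ and $h:G\to H$ such that all but at most $\delta|\Phi_n|$ elements $g\in\Phi_n$ satisfy
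\begin{equation}\label{interior}
k(dgu)=k(g)d^{-1}\quad\text{and}\quad h(dgu)=u^{-1}h(g)\qquad\text{for all }d\in D,\ u\in E.
\end{equation}
\end{lemma}

\begin{proof}
For finite sets $K,H$, let $P^+$ be the union and $P^-$ the intersection of the sets $Kd\times uH$ over $d\in D$ and $u\in E$. By amenability we can choose $K,H$ with $|P^-|\ge(1-\frac\delta2)|P^+|$.

Let $(V_g)_{g\in G}$ be independent random variables, uniformly distributed on $[0,1]$. Let $(k(g),h(g))$ be the pair $(p,p')\in K\times H$ that minimizes $V_{pgp'}$. Ties are broken by a fixed ordering of $K\times H$.

Call $g$ \emph{generic} if the map $(p,p')\mapsto pgp'$ is one-to-one on $P^+$. A non-generic $g$ solves one of finitely many equations $g^{-1}sg=s'$ with $s\ne e$. By Lemma~\ref{conj}, at most $\frac\delta2|\Phi_n|$ elements of $\Phi_n$ are non-generic if $n$ is large.

Let $g$ be generic. With probability at least $1-\frac\delta2$, the minimum of $V_{pgp'}$ over $P^+$ is attained at a unique point, which lies in $P^-$. This point is then the minimizer over every $Kd\times uH$, so it equals $(k(dgu)d,\,uh(dgu))$ for all $d$ and $u$. This gives \eqref{interior}. Hence the expected number of $g\in\Phi_n$ that violate \eqref{interior} is at most $\delta|\Phi_n|$, and some realization of $V$ has the required property.
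\end{proof}

\subsection{Random patterns}
We now construct random functions on $G$ that look independent under left translations and vary slowly under right translations.

Fix a finite set $D\ni e$. Fix two functions $\phi,\phi':\{\pm1\}^D\to\mathbb C$ of mean $0$ and $L^2$-norm $1$ with respect to the uniform distribution. Let $L\ge1$ be a common bound for $|\phi|$ and $|\phi'|$. For $\omega:G\to\{\pm1\}$ we write $\omega_D(g):=(\omega(dg))_{d\in D}$.

\begin{lemma}\label{pattern}
Let $E\ni e$ be finite and $\delta>0$. There is a constant $w$ with the following property. For every large $n$ there are a subset $\Phi^\circ$ of $\Phi:=\Phi_n$ with $|\Phi^\circ|\ge(1-\delta)|\Phi|$ and a random function $\omega:G\to\{\pm1\}$ such that the random elements
$$
\eta:=|\Phi|^{-1/2}\sum_{g\in\Phi^\circ}\phi(\omega_D(g))\,g,\qquad
\eta':=|\Phi|^{-1/2}\sum_{g\in\Phi^\circ}\phi'(\omega_D(g))\,g
$$
of $\CG$ satisfy the following.
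\begin{enumerate}
\item[(i)] For $g\in\Phi^\circ$, the word $\omega_D(g)$ is uniformly distributed. For each $v\in\{\pm1\}^D$, the variance of $|\{g\in\Phi^\circ\mid\omega_D(g)=v\}|/|\Phi|$ is at most $w/|\Phi|$.
\item[(ii)] $\|\eta u^{-1}-\eta\|_2\le3L\sqrt\delta$ for all $u\in E$, and the same holds for $\eta'$.
\item[(iii)] $\|\Ex(\eta\eta^*)\|_2\le2|D|$, and the same holds for $\eta'$.
\item[(iv)] $\Ex\|\eta^*\eta-{\eta'}^*\eta'\|_2\le9|D|$.
\end{enumerate}
\end{lemma}

The bounds in (iii) and (iv) do not depend on $E$. This is what Lemma~\ref{trans} requires.

\begin{proof}
Take $K,H,k,h$ from Lemma~\ref{cells}. Put $w:=|K||H|$ and $z(g):=k(g)gh(g)$. Let $\Phi^\circ$ be the set of $g\in\Phi$ such that $k(dg)=k(g)d^{-1}$ and $h(dg)=h(g)$ for all $d\in D$. It contains every $g\in\Phi$ that satisfies \eqref{interior}. We call the nonempty level sets of $z$ in $\Phi^\circ$ \emph{cells}. Each cell has at most $w$ elements.

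Let $\sigma(z,p)$, for $z\in G$ and $p\in K$, be independent fair signs. Put $\omega(g):=\sigma(z(g),k(g))$. Then
\begin{equation}\label{word}
\omega_D(g)=\big(\sigma(z(g),k(g)d^{-1})\big)_{d\in D}\qquad\text{for }g\in\Phi^\circ.
\end{equation}
So $\omega_D(g)$ is uniformly distributed, and the families of words attached to different cells are independent. The sum of the squared sizes of the cells is at most $w|\Phi|$. This proves (i).

Suppose that $g\in\Phi$ satisfies \eqref{interior}, that $u\in E$ and that $gu\in\Phi$. Then $gu\in\Phi^\circ$, $z(gu)=z(g)$ and $k(gu)=k(g)$. By \eqref{word}, $\eta(gu)=\eta(g)$. Hence, for large $n$, the element $\eta u^{-1}-\eta$ has at most $\delta|\Phi|+|\Phi\triangle\Phi u^{-1}|\le2\delta|\Phi|$ nonzero coefficients. Each is at most $2L|\Phi|^{-1/2}$ in absolute value. This proves (ii).

Let $\beta_n$ be the largest proportion of $g\in\Phi$ that solve a single equation $g^{-1}sg=s'$ or $gsg^{-1}=s'$, where $s\in(K^{-1}K\cup HH^{-1})\setminus\{e\}$ and $s'\in G$. By Lemma~\ref{conj}, $\beta_n\to0$.

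To prove (iii), write
$$
c:=\Ex(\eta\eta^*)=\sum\Ex\big(\eta(g')\overline{\eta(g)}\big)\,g'g^{-1}.
$$
The sum is over the pairs $(g,g')$ that lie in a common cell. There are at most $w|\Phi|$ such pairs, and each expectation is at most $|\Phi|^{-1}$ in absolute value. Let $c_1$ be the part of the sum with $h(g)=h(g')$, and let $c_2:=c-c_1$.

For a pair counted in $c_1$ we have $g'g^{-1}=k(g')^{-1}k(g)$. By \eqref{word}, its expectation vanishes unless $k(g)D^{-1}$ meets $k(g')D^{-1}$, that is, unless $g'g^{-1}\in D^{-1}D$. All coefficients of $c_1$ are at most $1$ in absolute value. So $\|c_1\|_2\le|D|$.

For a pair counted in $c_2$ with $g'g^{-1}=s$ we have
$$
g\,h(g)h(g')^{-1}g^{-1}=k(g)^{-1}k(g')s .
$$
For fixed $s$, this means that $g$ solves one of at most $w^2$ equations of the above kind. So each coefficient of $c_2$ is at most $w^2\beta_n$ in absolute value. Also $\|c_2\|_{\ell^1}\le w$. Hence $\|c_2\|_2^2\le w^3\beta_n\to0$, and (iii) follows.

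To prove (iv), order the cells. Let $\eta_Q$ and $\eta_Q'$ be the restrictions of $\eta$ and $\eta'$ to a cell $Q$. The pairs $(\eta_Q,\eta_Q')$ are independent and have mean zero. We have
$$
\eta^*\eta-{\eta'}^*\eta'=\Delta+O+O^*-O'-{O'}^*,
$$
where
$$
\Delta:=\sum_Q(\eta_Q^*\eta_Q-{\eta_Q'}^*\eta'_Q),\qquad O:=\sum_{Q<Q'}\eta_Q^*\eta_{Q'},
$$
and $O'$ is defined like $O$, using $\eta'$.

The summands of $O$ are orthogonal in the mean. Indeed, in two different pairs of cells some cell occurs only once. The elements $c_Q:=\Ex(\eta_Q\eta_Q^*)$ are positive in $M$, so $\tau(c_Qc_{Q'})\ge0$ for all $Q,Q'$. Their sum is $c$. Therefore
$$
\Ex\|O\|_2^2=\sum_{Q<Q'}\tau(c_Qc_{Q'})\le\tau(c^2)\le4|D|^2.
$$
The same bound holds for $O'$. It remains to show that $\Ex\|\Delta\|_2\to0$.

There are at most $|\Phi|$ cells, and $\|\eta_Q\|_{\ell^1},\|\eta'_Q\|_{\ell^1}\le wL|\Phi|^{-1/2}$. By independence,
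$$
\Ex\|\Delta-\Ex\Delta\|_2^2\le4w^4L^4/|\Phi|\to0.
$$
Next,
$$
\Ex\Delta=\sum\Ex\big(\overline{\eta(g)}\eta(g')-\overline{\eta'(g)}\eta'(g')\big)\,g^{-1}g',
$$
where the sum is again over the pairs in a common cell. If $k(g)=k(g')$, then $\omega_D(g)=\omega_D(g')$. The corresponding term then vanishes, because $\phi$ and $\phi'$ have the same norm. If $k(g)\ne k(g')$ and $g^{-1}g'=s$, then
$$
g^{-1}k(g')^{-1}k(g)\,g=s\,h(g')h(g)^{-1}.
$$
The argument used for $c_2$ now gives $\|\Ex\Delta\|_2^2\le4w^3\beta_n\to0$.
\end{proof}

\subsection{Approximation of the Bernoulli shift}
We keep $D$, $\phi$, $\phi'$ and $L$ as above. For a $G$-action $R$ on a space $Z$ and a function $y:Z\to\{\pm1\}$, we write $y_D(x):=(y(R_dx))_{d\in D}$.

\begin{proposition}\label{approx}
For each $\epsilon>0$ there are a measure preserving $G$-action $R$ on a standard nonatomic probability space $(Z,\nu)$, a measurable function $y:Z\to\{\pm1\}$ and an element $a\in\Ball$ such that
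\begin{enumerate}
\item[(i)] the distribution of $y_D$ is within $\epsilon$ of the uniform one in total variation;
\item[(ii)] $\|U_R(a)(\phi\circ y_D)-\phi'\circ y_D\|_{L^2(\nu)}<\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta\in(0,\frac12)$. The constants in $O(\cdot)$ below depend only on $D$ and $L$. We choose the parameters in the following order:
\begin{itemize}
\item[---] $r$ is given by Theorem~C;
\item[---] $q$ is an integer with $q\ge8r/\delta$;
\item[---] $E\ni e$ is a finite set with $36|D|(rq)^2|E|^{-1/2}<\delta$;
\item[---] $w$ is given by Lemma~\ref{pattern} for $E$ and $\delta$;
\item[---] $n_0$ is so large that for all $n\ge n_0$ Lemma~\ref{pattern} applies, $|d\Phi_n\setminus\Phi_n|\le\delta|\Phi_n|$ for $d\in D$, and $4rq2^{|D|}w\le\delta^2|\Phi_n|$.
\end{itemize}
Apply Theorem~C, with this $n_0$, to some free probability preserving action $R^0$. We obtain $\Psi_1,\dots,\Psi_r$ and $(B_i,\Theta_i)_{i\in I}$.

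For each pair $\alpha=(l,j)$ with $1\le l\le r$ and $1\le j\le q$, take a copy $(\omega_\alpha,\eta_\alpha,\eta_\alpha')$ of the random objects that Lemma~\ref{pattern} provides for $\Phi=\Psi_l$. Let all these copies be independent. Put $\bar\eta_l:=q^{-1}\sum_j\eta_{l,j}$, and define $\bar\eta_l'$ similarly.

\smallskip
\textbf{Claim I.} \emph{There is a realization for which}
\begin{gather}
\sum_{\alpha,\beta}\|\eta_\alpha^*\eta_\beta-{\eta'_\alpha}^*\eta'_\beta\|_2\le36|D|(rq)^2,\label{c1}\\
\sum_l\big(\|\bar\eta_l\|_2^2+\|\bar\eta'_l\|_2^2\big)\le\delta,\label{c2}\\
\bigg|\frac{|\{g\in\Psi_l^\circ\mid(\omega_{l,j})_D(g)=v\}|}{|\Psi_l|}-2^{-|D|}\bigg|\le2\delta\quad\text{for all }l,j,v.\label{c3}
\end{gather}

For $\alpha\ne\beta$, independence and Lemma~\ref{pattern}(iii) give
$$
\Ex\|\eta_\alpha^*\eta_\beta\|_2^2=\tau\big(\Ex(\eta_\alpha\eta_\alpha^*)\,\Ex(\eta_\beta\eta_\beta^*)\big)\le4|D|^2,
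$$
and likewise for $\eta'$. Together with Lemma~\ref{pattern}(iv), this shows that each term in \eqref{c1} has expectation at most $9|D|$. The $\eta_\alpha$ are independent and centered, with $\Ex\|\eta_\alpha\|_2^2\le1$, and so are the $\eta'_\alpha$. Hence the left side of \eqref{c2} has expectation at most $2r/q\le\delta/4$. By Markov's inequality, each of \eqref{c1} and \eqref{c2} fails with probability at most $\frac14$. By Lemma~\ref{pattern}(i) and Chebyshev's inequality, the same is true of \eqref{c3}. This proves Claim~I.

Fix such a realization. Put $b:=|E|^{-1}\sum_{u\in E}u^{-1}$, so that $\|b\|\le1$ and $\|b\|_2=|E|^{-1/2}$. By \eqref{c1} and the choice of $E$, Lemma~\ref{trans} applies with $\theta=\sqrt\delta$. In view of Lemma~\ref{pattern}(ii), it gives $a\in\Ball$ such that
\begin{equation}\label{aeta}
\|a\eta_\alpha-\eta_\alpha'\|_2\le7L\sqrt\delta\qquad\text{for every }\alpha.
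\end{equation}

Let $R$ be the direct product of $R^0$ and the Bernoulli $G$-shift with uniform base $\{1,\dots,q\}^I$. Denote its space by $(Z,\nu)$, and regard the $B_i$ as subsets of $Z$. Let $(j_i(x))_{i\in I}$ be the Bernoulli coordinate of $x\in Z$ at $e$. The random variables $j_i\circ R_g$, for $(i,g)\in I\times G$, are independent of each other and of the first factor. We set
$$
y(R_gx):=\omega_{l(i),j_i(x)}(g)\qquad\text{for }i\in I,\ x\in B_i,\ g\in\Theta_i,
$$
and $y:=1$ on the rest of $Z$. Thus each column of a tower is painted with one of $q$ patterns, chosen at random. Note that
\begin{equation}\label{mass}
1-\delta\le\sum_i|\Psi_{l(i)}|\,\nu(B_i)\le(1-\delta)^{-1}\le2.
\end{equation}

Call a level $R_gB_i$, $g\in\Theta_i$, \emph{good} if $g\in\Psi_{l(i)}^\circ$ and $Dg\subset\Theta_i$. On a good level,
\begin{equation}\label{good}
y_D(R_gx)=(\omega_{l(i),j_i(x)})_D(g),\qquad x\in B_i.
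\end{equation}
The $i$-th tower has at most $(1+2|D|)\delta|\Psi_{l(i)}|$ levels that are not good. So the good levels have total measure $1-O(\delta)$. It now follows from \eqref{c3}, \eqref{mass} and \eqref{good} that $\nu(y_D=v)=2^{-|D|}+O(\delta)$ for every word $v$. This gives (i) for small $\delta$.

Put $\chi_{i,j}:=1_{B_i}\cdot(1_{\{j_i=j\}}-q^{-1})$. For a family $\mathbf v=(v_{i,j})_{i\in I,\,j\le q}$ of elements of $\CG$, let
$$
W(\mathbf v):=\sum_{i,j}|\Psi_{l(i)}|^{1/2}\,U_R(v_{i,j})\chi_{i,j}.
$$
The functions $U_R(g)\chi_{i,j}$ and $U_R(g')\chi_{i',j'}$ are orthogonal whenever $(g,i)\ne(g',i')$. For fixed $i$ and scalars $c_j$ we have $\|\sum_jc_j\chi_{i,j}\|^2\le\nu(B_i)q^{-1}\sum_j|c_j|^2$. Hence, by \eqref{mass},
\begin{equation}\label{W}
\|W(\mathbf v)\|_{L^2(\nu)}\le\sqrt2\,\max_{i,j}\|v_{i,j}\|_2.
\end{equation}
Clearly, $U_R(a)W(\mathbf v)=W(a\mathbf v)$. Let $\boldsymbol\eta:=(\eta_{l(i),j})_{i,j}$ and $\boldsymbol\eta':=(\eta'_{l(i),j})_{i,j}$.

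\smallskip
\textbf{Claim II.} \emph{$\|\phi\circ y_D-W(\boldsymbol\eta)\|=O(\sqrt\delta)$ and $\|\phi'\circ y_D-W(\boldsymbol\eta')\|=O(\sqrt\delta)$.}
\smallskip

Let $v_{i,j}$ be the restriction of $\eta_{l(i),j}$ to $\Theta_i$. Then $\|v_{i,j}-\eta_{l(i),j}\|_2\le L\sqrt\delta$. By \eqref{W}, $\|W(\mathbf v)-W(\boldsymbol\eta)\|=O(\sqrt\delta)$. Consider the function
$$
\psi:=\sum_{i,j}|\Psi_{l(i)}|^{1/2}\,U_R(v_{i,j})1_{B_i\cap\{j_i=j\}}.
$$
The levels are disjoint, so $|\psi|\le L$. By \eqref{good}, $\psi=\phi\circ y_D$ on the good levels. Hence $\|\psi-\phi\circ y_D\|=O(\sqrt\delta)$. Finally,
$$
\psi-W(\mathbf v)=\sum_i|\Psi_{l(i)}|^{1/2}\sum_{g\in\Theta_i}\bar\eta_{l(i)}(g)1_{R_gB_i}.
$$
By \eqref{c2} and \eqref{mass}, the squared norm of this function is at most $2\delta$. The argument for $\phi'$ is the same, and Claim~II is proved.

By \eqref{aeta} and \eqref{W},
$$
\|U_R(a)W(\boldsymbol\eta)-W(\boldsymbol\eta')\|=\|W(a\boldsymbol\eta-\boldsymbol\eta')\|=O(\sqrt\delta).
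$$
Since $\|U_R(a)\|\le1$, Claim~II now yields (ii) for small $\delta$.
\end{proof}

\subsection{Generic actions}
Let $(X,\mu)$ be the probability space on which the elements of $\mathcal A_G$ act. We use two standard facts (see \cite{FoWe} and \cite{Ke}).

\begin{thmD}
For a countably infinite amenable group $G$, the free actions form a dense $G_\delta$ in $\mathcal A_G$, and the conjugacy class of each free ergodic action is dense in $\mathcal A_G$.
\end{thmD}

Together with Theorem~D, the next result completes the proof of Theorem~\ref{main2}.

\begin{theorem}\label{generic}
The set of $T\in\mathcal A_G$ such that $U_T^0$ is irreducible is a dense $G_\delta$.
\end{theorem}

\begin{proof}
For unit vectors $f,f'\in L^2_0(X,\mu)$ and $\epsilon>0$, put
$$
\mathcal O(f,f',\epsilon):=\{T\in\mathcal A_G\mid\|U_T(a)f-f'\|<\epsilon\text{ for some }a\in\Ball\}.
$$
This set is open. Let $\mathcal O$ be the intersection of these sets over all rational $\epsilon>0$ and all $f,f'$ from a countable dense subset of the unit sphere of $L_0^2$. Suppose that $T\in\mathcal O$. The operators $U_T(a)$, $a\in\Ball$, are contractions, so every unit vector of $L^2_0$ is cyclic for $U_T^0$. Hence $U^0_T$ is irreducible. Conversely, if $U_T^0$ is irreducible then $T\in\mathcal O$ by the Kaplansky density theorem. It remains to show that each $\mathcal O(f,f',\epsilon)$ is dense.

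By Theorem~D it suffices to approximate an action $T$ that is isomorphic to the Bernoulli shift with base $(\frac12,\frac12)$. So there is $y^0:X\to\{\pm1\}$ such that the functions $y^0\circ T_g$, $g\in G$, are independent fair signs and generate the $\sigma$-algebra. Take finite sets $D_m\ni e$ that increase to $G$. Choose functions $\phi_m,\phi'_m$ on $\{\pm1\}^{D_m}$, of mean $0$ and norm $1$, such that
$$
\phi_m\circ y^0_{D_m}\to f\quad\text{and}\quad\phi'_m\circ y^0_{D_m}\to f'\quad\text{in }L^2.
$$
Here $y^0_{D_m}$ is formed with the action $T$. Let $L_m\ge1$ be a bound for $|\phi_m|$ and $|\phi_m'|$.

Apply Proposition~\ref{approx} to $D_m,\phi_m,\phi'_m$ and $\epsilon_m:=(mL_m)^{-2}$. By part (i) of that proposition, we can transfer the resulting system to $(X,\mu)$ by an isomorphism in such a way that we obtain $T^m\in\mathcal A_G$, $y^m:X\to\{\pm1\}$ and $a_m\in\Ball$ with
\begin{equation}\label{couple}
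\mu\big(\{x\mid y^m(T^m_dx)=y^0(T_dx)\text{ for all }d\in D_m\}\big)\ge1-\epsilon_m.
\end{equation}
By part (ii) and \eqref{couple},
$$
\|U_{T^m}(a_m)(\phi_m\circ y^0_{D_m})-\phi_m'\circ y^0_{D_m}\|\le\epsilon_m+4L_m\sqrt{\epsilon_m}\to0.
$$
Hence $T^m\in\mathcal O(f,f',\epsilon)$ for all large $m$.

Let $d,g\in G$, and let $m$ be so large that $d,dg\in D_m$. By \eqref{couple}, off a set of measure at most $2\epsilon_m$,
$$
(y^0\circ T_d)\circ T^m_g=y^m\circ T^m_{dg}=(y^0\circ T_d)\circ T_g.
$$
The functions $y^0\circ T_d$ generate the $\sigma$-algebra. So $T_g^m\to T_g$ weakly for each $g$, that is, $T^m\to T$ in $\mathcal A_G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{msj}]
Let $U_T^0$ be irreducible. It has no nonzero finite dimensional subrepresentation, so $T$ is weakly mixing. The Markov operator of a $2$-fold self-joining commutes with $U_T$, fixes the constants and preserves $L_0^2$. By Schur's lemma it is a scalar $c$ on $L_0^2$. Hence the joining equals $c\mu_\Delta+(1-c)\mu\otimes\mu$, where $\mu_\Delta$ is the diagonal joining. Since $\mu_\Delta\perp\mu\otimes\mu$, we have $0\le c\le1$.

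The conditional expectation onto a factor is such a Markov operator and is a projection. So $c\in\{0,1\}$ for it, and $T$ is prime. The Koopman operator of a measure preserving transformation that commutes with $T$ is such a Markov operator and is an isometry. So $c=1$ for it, and the centralizer of $T$ is trivial.
\end{proof}

\begin{remark}
Amenability was used in Theorems~C and~D and in Lemmas~\ref{conj}--\ref{pattern}. We do not know whether every ICC group has a faithful probability preserving action $T$ with $U_T^0$ irreducible.
\end{remark}

\begin{thebibliography}{FHTV}

\bibitem[Ag]{Ag} O. N. Ageev, \emph{A typical dynamical system is not simple or semisimple}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 1625--1636.

\bibitem[AvKo]{AvKo} N. Avraham-Re'em and Z. Kosloff, \emph{Asymmetry of $\ell^2$-cohomology via skewed F\o lner geometry}, arXiv:2605.12360.

\bibitem[BaMu]{BaMu} U. Bader and R. Muchnik, \emph{Boundary unitary representations---irreducibility and rigidity}, J. Mod. Dyn. \textbf{5} (2011), 49--69.

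\bibitem[CoSt]{CoSt} M. Cowling and T. Steger, \emph{The irreducibility of restrictions of unitary representations to lattices}, J. Reine Angew. Math. \textbf{420} (1991), 85--98.

\bibitem[DaDu]{DaDu} A. I. Danilenko and A. Dudko, \emph{Irreducible Koopman representations for nonsingular actions on boundaries of rooted trees}, preprint.

\bibitem[DaLe]{DaLe} A. I. Danilenko and M. Lema\'nczyk, \emph{Ergodic cocycles of IDPFT systems and nonsingular Gaussian actions}, Ergodic Theory Dynam. Systems \textbf{42} (2022), 1624--1654.

\bibitem[DaVi]{DaVi} A. I. Danilenko and M. I. Vieprik, \emph{Rank-one nonsingular actions of countable groups and their odometer factors}, preprint.

\bibitem[dJ]{dJ} A. del Junco, \emph{A simple map with no prime factors}, Israel J. Math. \textbf{104} (1998), 301--320.

\bibitem[Du]{Du} A. Dudko, \emph{On irreducibility of Koopman representations corresponding to measure contracting actions}, Groups Geom. Dyn. \textbf{12} (2018), 1417--1427.

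\bibitem[DuGr]{DuGr} A. Dudko and R. Grigorchuk, \emph{On irreducibility and disjointness of Koopman and quasi-regular representations of weakly branch groups}, Contemp. Math. \textbf{692} (2017), 51--66.

\bibitem[DuMc]{DuMc} A. M. Duguid and D. H. McLain, \emph{FC-nilpotent and FC-soluble groups}, Proc. Cambridge Philos. Soc. \textbf{52} (1956), 391--398.

\bibitem[FiPi]{FiPi} A. Fig\`a-Talamanca and M. A. Picardello, \emph{Harmonic analysis on free groups}, Marcel Dekker, 1983.

\bibitem[FoWe]{FoWe} M. Foreman and B. Weiss, \emph{An anti-classification theorem for ergodic measure preserving transformations}, J. Eur. Math. Soc. \textbf{6} (2004), 277--292.

\bibitem[FHTV]{FHTV} J. Frisch, Y. Hartman, O. Tamuz and P. Vahidi Ferdowsi, \emph{Choquet--Deny groups and the infinite conjugacy class property}, Ann. of Math. \textbf{190} (2019), 307--320.

\bibitem[Ga]{Ga} \L. Garncarek, \emph{Boundary representations of hyperbolic groups}, arXiv:1404.0903.

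\bibitem[Gl]{Gl} E. Glasner, \emph{Ergodic theory via joinings}, Amer. Math. Soc., 2003.

\bibitem[Ha]{Ha} U. Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. \textbf{37} (1975), 271--283.

\bibitem[Ka]{Ka} S. Kakutani, \emph{On equivalence of infinite product measures}, Ann. of Math. \textbf{49} (1948), 214--224.

\bibitem[Ke]{Ke} A. S. Kechris, \emph{Global aspects of ergodic group actions}, Amer. Math. Soc., 2010.

\bibitem[KeLi]{KeLi} D. Kerr and H. Li, \emph{Ergodic theory: independence and dichotomies}, Springer, 2016.

\bibitem[Ki]{Ki} J. L. King, \emph{The generic transformation has roots of all orders}, Colloq. Math. \textbf{84/85} (2000), 521--547.

\bibitem[Mc]{Mc} D. H. McLain, \emph{Remarks on the upper central series of a group}, Proc. Glasgow Math. Assoc. \textbf{3} (1956), 38--44.

\bibitem[Ne]{Ne} B. H. Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. \textbf{29} (1954), 236--248.

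\bibitem[OrWe]{OrWe} D. S. Ornstein and B. Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. \textbf{48} (1987), 1--141.

\bibitem[Uh]{Uh} A. Uhlmann, \emph{The ``transition probability'' in the state space of a $*$-algebra}, Rep. Math. Phys. \textbf{9} (1976), 273--279.

\bibitem[Ve]{Ve} A. M. Vershik, \emph{Nonfree actions of countable groups and their characters}, J. Math. Sci. \textbf{174} (2011), 1--6.

\end{thebibliography}

\end{document}
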